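\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\mc}{\mathcal}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}

\title{Random walk on the exclusion process:\\
strong law of large numbers and a concentration inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A random walk driven by the symmetric simple exclusion process moves in an environment that mixes too slowly for the general theory of dynamic random environments. Outside perturbative regimes, a law of large numbers has been available only in dimension one, through monotonicity, and with a critical density left out. We prove the strong law of large numbers, with a deterministic velocity, in every dimension, at every density, at every rate of the exclusion process, and for all uniformly elliptic local nearest-neighbour transition probabilities. In the proof, the exclusion process resembles a cooling random environment: in front of a fast walk, the environment can be resampled once per geometric scale at a polynomially small cost. The comparison rests on a concentration inequality for adaptive algorithms that read a randomly shuffled configuration.
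\end{abstract}

\section{Introduction, main results and discussion}

A random walk in a dynamic random environment has a deterministic velocity when the environment forgets its past quickly and uniformly (Avena, den Hollander and Redig~\cite{AHR11}). In dimension one, a fast enough polynomial decay of covariances suffices (Blondel, Hil\'ario and Teixeira~\cite{BHT20}). Conservative particle systems meet neither requirement. Their density fluctuations spread diffusively, and a slow walk can meet the same particles again and again.

The standard example is \emph{Random Walk on the Symmetric Exclusion Process} (RWSEP). In dimension one it can be slowed down at a subexponential cost~\cite{AHR10}, and simulations suggest anomalous fluctuations~\cite{AT12}. Limit theorems were first obtained for a strong drift~\cite{ASV13} and for very fast or very slow exclusion dynamics~\cite{HS15}. For a walk that reacts only to the site it occupies, Hil\'ario, Kious and Teixeira~\cite{HKT20} proved a Strong Law of Large Numbers (SLLN) at all densities with at most two exceptions. Conchon-Kerjan, Kious and Rodriguez~\cite{CKR24} showed that the two exceptions coincide. For environments with a drift, see~\cite{CP26}. The non-perturbative arguments use that one-dimensional trajectories are ordered and depend monotonically on the environment. For conservative environments in dimension $d\ge2$, the results known to us need parameters that force the walk to be ballistic, as in~\cite{BHSST19}.

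In this paper we prove the SLLN for RWSEP with no restriction on the dimension or the parameters. The proof has parallels with the work of Avena, Chino, da Costa and den Hollander~\cite{ACCH19} on \emph{cooling} random environments, which are resampled along an increasingly sparse sequence of times. There the walk splits into independent pieces, a martingale argument shows that quenched quantities concentrate on each piece, and a polynomial error per piece is enough to assemble the pieces. The exclusion process is never resampled. We show that a walk with positive speed can nevertheless be treated as if it were.

\medskip\noindent{\bf Outline.}
Section~\ref{s:sep} collects facts about the exclusion process and Section~\ref{s:model} defines the walk. The SLLN and three supporting theorems are stated in Section~\ref{s:results} and discussed in Section~\ref{s:disc}. The supporting theorems are proved in Sections~\ref{s:weight}--\ref{s:pers}, and the SLLN in Section~\ref{s:slln}.

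\subsection{SEP: some basic facts}\label{s:sep}

Fix $d\in\N$, a rate $\gamma>0$ and a density $\rho\in(0,1)$. Distances are measured in the supremum norm, and $B_r=[-r,r]^d\cap\Z^d$. The \emph{level} of a site is $h(x)=x\cdot e_1$. Shifts act by $\theta_x\eta=\eta(x+\cdot)$. We write $\nu$ for the Bernoulli$(\rho)$ product measure, on any index set. Constants $c,C\in(0,\infty)$ may depend on the model and may change between lines.

\begin{definition}[{\bf SEP}]
Attach independent Poisson clocks of rate $\gamma$ to the edges of $\Z^d$. Each site holds one \emph{token}, and when a clock rings the two tokens on its edge are exchanged. Each token carries a fixed \emph{label} in $\{0,1\}$, and the labels are independent of the clocks. The \emph{Symmetric Exclusion Process} is $(\eta_t)_{t\ge0}$, where $\eta_t(x)$ is the label of the token at $x$ at time $t$.
\end{definition}

The measure $\nu$ is invariant. Followed forwards or backwards in time, a token performs a continuous-time simple random walk. Its displacement $W$ and its transition kernel $p_t$ satisfy
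\begin{equation}\label{e:srw}
\sup_xp_t(x)\le Ct^{-d/2},\qquad 
\PP\Big(\sup_{s\le t}|W_s|\ge u\Big)\le Ce^{-c\min(u,\,u^2/t)}.
\end{equation}
We use two further results.

\begin{proposition}[{\bf Negative correlations}~\cite{L85,A88}]\label{p:neg}
Let $\mc Y_t$ be the set occupied at time $t$ by the tokens that start in a given deterministic set. For distinct sites $z_1,\dots,z_k$,
\[
\PP(z_1,\dots,z_k\in\mc Y_t)\le\prod_{i=1}^k\PP(z_i\in\mc Y_t).
\]
\end{proposition}

Consider finitely many disjoint finite sets of sites, called \emph{boxes}. To \emph{shuffle} a configuration is to apply an independent uniform permutation in each box. Let $\Pi u(\eta)$ be the mean of $u$ over the shuffles of $\eta$.

\begin{proposition}[{\bf Poincar\'e inequality}~\cite{CLR10}]\label{p:gap}
Suppose that the boxes are cubes of side $\ell$. Put
\[
\mc D(u)=\frac\gamma2\sum_{\{x,y\}}\int\big(u(\eta^{xy})-u(\eta)\big)^2\,\nu(d\eta),
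\]
where the sum runs over the edges contained in a box and $\eta^{xy}$ is $\eta$ with the values at $x,y$ exchanged. Then $\|u-\Pi u\|_{L^2(\nu)}^2\le C\ell^2\,\mc D(u)$, with $C=C(d,\gamma)$.
\end{proposition}

Indeed, by~\cite{CLR10} the exclusion process in a cube, with any non-trivial number of particles, has the spectral gap of a single particle. This gap is at least $c\ell^{-2}$, and the gap of a product chain is the smallest gap of its factors.

Relative entropy is denoted by $H(\cdot\mid\cdot)$. We use its chain rule, Pinsker's inequality, and the bound
\begin{equation}\label{e:ent}
Q(S)\le\frac{H(Q\mid\nu)+\log2}{\log(1+1/\nu(S))}.
\end{equation}

\subsection{RWSEP: the model}\label{s:model}

Fix $R\in\N_0$ and $\kappa>0$. For each $\eta\in\{0,1\}^{\Z^d}$, let $\alpha(\eta,\cdot)$ be a probability vector on $\{\pm e_1,\dots,\pm e_d\}$. Assume that
\begin{equation}\label{e:ass}
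\alpha(\eta,\cdot)\text{ depends only on }\eta|_{B_R},\qquad \alpha(\eta,e)\ge\kappa\quad\text{for all }\eta,e.
\end{equation}

\begin{definition}[{\bf RWSEP}]
Given $(\eta_t)_{t\ge0}$, the walk $X=(X_n)_{n\in\N_0}$ is the Markov chain with $X_0=0$ that jumps from $x$ at time $n$ to $x+e$ with probability $\alpha(\theta_x\eta_n,e)$. We write $P_Q$ for the joint law of clocks, labels and walk when $\eta_0$ has law $Q$, and $P=P_\nu$.
\end{definition}

We generate the step at time $n$ from an independent uniform variable $U_n\in[0,1]$, in such a way that it equals $e_1$ whenever $U_n\le\kappa$. Such a step is called \emph{forced}.

At time $n$ the walk \emph{sees} the tokens in $X_n+B_R$. Let $\mc F_n$ be generated by the clocks up to time $n$, by $U_0,\dots,U_{n-1}$, and by the labels of the tokens seen before time $n$. Under $P$, given $\mc F_n$, the labels of the other tokens are i.i.d.\ Bernoulli$(\rho)$. Hence, if the tokens seen before time $n$ receive new independent labels, then the resulting configuration at time $n$ has law $\nu$ and is independent of $\mc F_n$. We call this operation \emph{resampling}.

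\subsection{Main results}\label{s:results}

Assumption~\eqref{e:ass} is in force throughout.

\begin{theorem}[{\bf SLLN for RWSEP}]\label{t:slln}
For all $d\ge1$, $\gamma>0$ and $\rho\in(0,1)$ there is a deterministic $v\in\R^d$ such that
\[
\lim_{n\to\infty}\frac{X_n}{n}=v\qquad P\text{-a.s.}
\]
\end{theorem}

The proof has three ingredients. The first turns a positive speed along a subsequence into a positive speed at all times, on an event of positive probability.

\begin{definition}[{\bf Ballistic weight}]
Let $a\in(0,1)$. A \emph{ballistic weight of speed $a$} is a measurable function $g$ of the path $X$, with values in $[0,1]$, such that $p=E[g(X)]>0$ and, for some $K<\infty$:
\begin{itemize}
\item[$(W1)$] $g(X)=0$ unless $h(X_s)\ge as-K$ for all $s\in\N_0$.
\item[$(W2)$] $E\big[g(X)\,\#\{s\colon h(X_s)\in I\}\big]\le1+(|I|+K)/a$ for every interval $I$, where $|I|$ is its length.
\end{itemize}
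\end{definition}

\begin{theorem}[{\bf Existence of ballistic weights}]\label{t:weight}
Let $d\ge1$ and $a>0$. If $\limsup_n h(X_n)/n>a$ with positive $P$-probability, then there is a ballistic weight of speed $a$.
\end{theorem}

The second ingredient does not involve the walk. Let $\Lambda$ be a finite set, partitioned into boxes $\Delta$ of equal size $V$.

\begin{definition}[{\bf Observer}]
An \emph{observer} of $\eta\in\{0,1\}^\Lambda$ has a random seed, independent of $\eta$. On the basis of the seed and the answers received so far, it either asks for the value of $\eta$ at a new site, or stops and returns an output $Y\in[0,1]$. We write $m_\Delta$ for its number of queries in $\Delta$, and $\EE_\nu$ for expectation when $\eta$ has law $\nu$. Its \emph{quenched mean} $u(\eta)$ is the expected output when it is run on a shuffle of $\eta$.
\end{definition}

From now on $\delta=1/100$. No exponent below is optimised.

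\begin{theorem}[{\bf Concentration of the quenched mean}]\label{t:conc}
There is a $C=C(d,\rho)$ with the following property. Let $r\ge2$, $|\Lambda|\le r^{d+1}$ and $V\ge r^{0.9}$. Suppose that an observer makes at most $r^{1.01}$ queries and that
\begin{equation}\label{e:reveal}
\EE_\nu[Y\,m_\Delta]\le r^{0.61}\qquad\text{for every box }\Delta.
\end{equation}
Then
\begin{equation}\label{e:conc}
\nu\big(\eta\colon u(\eta)<\EE_\nu[Y]-Cr^{-\delta}\big)\le Ce^{-r^{2\delta}/2}.
\end{equation}
Consequently, for every law $Q$ on $\{0,1\}^\Lambda$,
\begin{equation}\label{e:concQ}
\int u\,dQ\ge\EE_\nu[Y]-Cr^{-\delta}-Cr^{-2\delta}H(Q\mid\nu).
\end{equation}
\end{theorem}

The third ingredient says that long ballistic stretches remain fairly likely when the initial law is not $\nu$. Call a law $Q$ on $\{0,1\}^{\Z^d}$ \emph{$(A,r_0)$-tame} if
\begin{equation}\label{e:tame}
Q(S)\le r^A\nu(S)+r^{-1}
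\end{equation}
for all integers $r\ge r_0$ and all events $S$ that depend only on $\eta|_{B_r}$.

\begin{theorem}[{\bf Persistence of ballistic stretches}]\label{t:pers}
Let $d\ge2$, and suppose that there is a ballistic weight of speed $a$. For every $A$ there are $c>0$ and $r_*$ such that, for all integers $r_0\ge r_*$, all $(A,r_0)$-tame $Q$ and all $n\in\N$,
\[
P_Q\big(h(X_s)>as\text{ for }1\le s\le n\big)\ge c\,\kappa^{r_0}\,n^{-\delta/2}.
\]
\end{theorem}

Theorem~\ref{t:slln} follows by counting. If the walk could be both faster and slower than $a$, then it would have about $n$ opportunities before time $n$ to switch from slow to fast motion. By Theorem~\ref{t:pers}, these succeed with probability much larger than $1/n$. However, at most one of them can succeed.

\subsection{Discussion}\label{s:disc}

\paragraph{Relation with cooling.}
Lemma~\ref{l:junction} is the counterpart of a resampling time in~\cite{ACCH19}, and Theorem~\ref{t:conc} replaces the concentration inequality for quenched cumulants proved there. Both inequalities come from the Azuma--Hoeffding bound. In~\cite{ACCH19} the martingale reveals sites, and local times are truncated. Here it reveals independent runs of the walk, and the overlap between runs is truncated.

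\paragraph{Role of the dimension.}
During a time $r$, the exclusion process shuffles cubes of side almost $\sqrt r$. On average, a ballistic walk reads about $\sqrt r$ labels from such a cube. For $d\ge2$ this is a vanishing fraction of the cube. For $d=1$ it is not, and we use the ordering of trajectories instead. We need~\eqref{e:reveal} to be a bound on the mean only, because for $d=2$ we cannot exclude that the walk occasionally reads an entire cube.

\paragraph{Other sources.}
The use of records in Section~\ref{s:weight} is modelled on Zerner's argument for static environments~\cite{Z02}. That the walk can outrun the particles it has seen is also the basis of the renewal structures in~\cite{ASV13,HS15,HKT20}. Forced steps are used as in Comets and Zeitouni~\cite{CZ04}. Deducing local equilibrium from entropy dissipation goes back to Guo, Papanicolaou and Varadhan~\cite{GPV88}. Benjamini, Schramm and Wilson~\cite{BSW05} compare independent runs of an algorithm that is unlikely to read any given bit. Tolerating a small loss on every scale is reminiscent of uniqueness criteria for $g$-measures~\cite{JOP12}.

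\paragraph{Comparison and open problems.}
Ruling out two opposite velocities is the dynamic analogue of the directional zero--one law. For static environments with finite range of dependence and $d\ge3$, that law is the subject of the recent preprint~\cite{O26}. It does not cover the exclusion process, and we do not use it.

Table~\ref{tab} summarises the situation as far as we know it. We treat nearest-neighbour walks in discrete time. Our proof gives no formula for $v$, no criterion for $v\ne0$, and no information on fluctuations.

\begin{table}[htbp]
\centering\small
\begin{tabular}{|l|c|c|}\hline
&$d=1$&$d\ge2$\\\hline\hline
SLLN, earlier work&$R=0$, all but one density&no non-perturbative result\\\hline
SLLN, Theorem~\ref{t:slln}&all $R$, all densities&all $R$, all densities\\\hline
Fluctuations, $v\ne0$&Gaussian in the setting of~\cite{HKT20}&{\bf open in general}\\\hline
Fluctuations, $v=0$&{\bf open}&{\bf open}\\\hline
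\end{tabular}
\caption{Limit theorems for RWSEP.}\label{tab}
\end{table}

\section{Ballistic weights}\label{s:weight}

This section contains the proof of Theorem~\ref{t:weight}. We first show that tokens seldom keep up with a ballistic walk.

\subsection{Fast tokens}

Fix $b>0$. Let $F_{t,k}$ be the event that some token seen at time $t$ gains at least $bk/2$ levels between times $t$ and $t+k$. Given everything up to time $t$, this event has a deterministic probability $\pi_k$, and $\pi_k\le Ce^{-ck}$ by~\eqref{e:srw}. Call a time $m$ \emph{$J$-bad} if $F_{t,k}$ occurs for some $t,k\in\N_0$ with $k\ge J$ and $t<m\le t+k$. Let $N_J(n)$ be the number of $J$-bad times in $[0,n]$, and put
\[
\eps_J=\sum_{k\ge J}k\pi_k,
\]
which tends to zero as $J\to\infty$.

\begin{lemma}[{\bf Bad times are rare}]\label{l:bad}
The following holds for every initial law, also when finitely many initial steps are conditioned to be forced. Each fixed time is $J$-bad with probability at most $\eps_J$. Moreover,
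\begin{equation}\label{e:bad}
\big\|(N_J(n)-\eps_Jn)^+\big\|_{L^2}\le C\sqrt n,\qquad
\limsup_{n\to\infty}\frac{N_J(n)}n\le2\eps_J\quad\text{a.s.}
\end{equation}
\end{lemma}

\begin{proof}
The first claim is a union bound. Next,
\[
N_J(n)\le\sum_{k\ge J}k\sum_{t<n}\one_{F_{t,k}}.
\]
The events $F_{t,k}$ and $F_{t',k}$ are independent when $|t-t'|\ge k$. The inner sum therefore has mean $n\pi_k$ and variance at most $2kn\pi_k$, and Minkowski's inequality gives the $L^2$-bound. The almost sure bound follows from the Borel--Cantelli lemma along powers of two and the monotonicity of $N_J$.
\end{proof}

\subsection{Proof of Theorem~\ref{t:weight}}

\begin{proof}
Choose $a<a_1<a_2$ such that $\limsup_nh(X_n)/n>a_2$ with positive probability. Define bad times with $b=a$. Call $m$ a \emph{record} if
\[
h(X_m)-a_1m\ge h(X_t)-a_1t\qquad\text{for all }t\le m.
\]
If $h(X_n)\ge a_2n$, then $[0,n]$ contains at least $(a_2-a_1)n$ records.

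\medskip\noindent{\bf 1. Comparison with a fresh start.}
Fix $J$ and a sequence $\omega$ of $L$ steps. Let $P(\omega)$ be the probability that the walk begins with $\omega$. Let $D_m$ be the event that the $L$ steps after time $m$ are given by $\omega$, and that no token seen before time $m$ is seen at a time $m+s$ with $J\le s<L$. We claim that
\begin{equation}\label{e:dom}
P(D_m\mid\mc F_m)\le\kappa^{-J}P(\omega).
\end{equation}
Condition in addition on all clocks and labels. The tokens visible along $\omega$ are then determined. If they violate the requirement in $D_m$, then $D_m$ is impossible. Otherwise its probability is a product of $L$ values of $\alpha$. Resampling at time $m$ affects only the first $J$ factors, which lie in $[\kappa,1]$. The product after resampling has conditional mean $P(\omega)$ given $\mc F_m$. This proves~\eqref{e:dom}.

Since $D_m\in\mc F_{m+L}$, we may apply the strong law for bounded martingale differences in each residue class modulo $L$. It shows that, almost surely, for all $J$ and $\omega$,
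\begin{equation}\label{e:freq}
\limsup_{n\to\infty}\frac1n\sum_{m<n}\one_{D_m}\le\kappa^{-J}P(\omega).
\end{equation}

\medskip\noindent{\bf 2. A stationary limit.}
Fix a realisation for which~\eqref{e:freq} and the almost sure bounds in~\eqref{e:bad} hold, and for which $h(X_{n_i})\ge a_2n_i$ along a sequence $n_i\to\infty$. Mark each time $m$ with the step $X_{m+1}-X_m$, the indicator that $m$ is a record, and the indicators that $m$ is $J$-bad, $J\in\N$. The marks lie in a compact space. Let $\widetilde P$ be a limit point of the empirical measures of the first $n_i$ shifts of the marked sequence. It is stationary, and we extend it to times in $\Z$. We recover a path with $X_0=0$ from the steps. By construction,
\[
\widetilde P(0\text{ is a record})\ge a_2-a_1,\qquad \widetilde P(0\text{ is $J$-bad})\le2\eps_J.
\]
If $0$ is a record, then by Poincar\'e recurrence there are a.s.\ infinitely many records $s>0$. Each of them satisfies $h(X_s)\ge a_1s$. By the ergodic theorem $h(X_s)/s$ converges, so its limit is at least $a_1>a$. We can therefore choose first $K$ and then $J$, with $aJ/2\ge K+2R$, such that
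\[
\mc C=\{0\text{ is a record and is not $J$-bad},\ h(X_s)\ge as-K\text{ for all }s\ge0\}
\]
has positive $\widetilde P$-probability. Put $\mu=\widetilde P(\mc C,\ (X_s)_{s\ge0}\in\cdot\,)$.

\medskip\noindent{\bf 3. Absolute continuity.}
Let $\omega$ be a finite sequence of steps whose path satisfies $h(X_s)\ge as-K$ throughout. In the fixed realisation, let $m$ be a record that is not $J$-bad and is followed by $\omega$. Suppose that a token is seen at a time $t<m$ and again at time $m+s$, with $J\le s<L$. In time $k=m+s-t\ge J$ it has gained at least
\[
a_1(m-t)+as-K-2R\ge ak/2
\]
levels, which makes $m$ a $J$-bad time. Thus no such token exists, and $D_m$ occurs. By~\eqref{e:freq}, $\mu\le\kappa^{-J}P$ on cylinders, and hence on all measurable sets of paths. The function $g=\kappa^J\,d\mu/dP$ has a version with values in $[0,1]$ that satisfies $(W1)$, and its mean is positive.

\medskip\noindent{\bf 4. The occupation bound.}
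Call $t\in\Z$ a \emph{cone time} if $h(X_{t+s})-h(X_t)\ge as-K$ for all $s\ge0$. By stationarity, the left-hand side of $(W2)$ is at most
\[
\sum_{s\ge0}\widetilde P\big(0\text{ is a cone time},\,h(X_s)\in I\big)
=\widetilde E\,\#\big\{s\ge0\colon -s\text{ is a cone time},\,-h(X_{-s})\in I\big\}.
\]
Two elements $s>s'$ of the last set satisfy $a(s-s')-K\le|I|$. This gives $(W2)$.
\end{proof}

\section{Concentration of the quenched mean}\label{s:conc}

We prove Theorem~\ref{t:conc} by running many copies of the observer on the same configuration. Given the configuration they are independent, so that their average output estimates $u(\eta)$. We show that they are also almost independent when the configuration is not given.

\subsection{Replicas}

Put
\[
L=\lceil r^{4\delta}\rceil,\qquad\lambda=r^\delta,\qquad T=r^{1.67}.
\]
Sample $\eta$ from $\nu$, and run $L$ \emph{replicas} of the observer one after the other, with independent seeds and shuffles. We realise a shuffle by a uniform random ordering of each box. The $m$-th query in a box \emph{draws} the $m$-th site of the ordering, and is answered by the value of $\eta$ there. Let $Y_i$ be the output of replica $i$. Let $\mc H_i$ be generated by the seeds, orderings and answers of the first $i$ replicas.

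For given $i$, let $\mc K_\Delta$ be the set of sites of $\Delta$ drawn by the first $i$ replicas, and let $k_\Delta=|\mc K_\Delta|$. Given $\mc H_i$, the values of $\eta$ outside these sets are i.i.d.\ Bernoulli$(\rho)$. Define
\[
\mc G_i=\Big\{\Big|\sum_{x\in\mc K_\Delta}(\eta(x)-\rho)\Big|\le\lambda\sqrt{k_\Delta}\text{ for all }\Delta\Big\}.
\]
Listed in order of discovery, the values in a box form an initial segment of an i.i.d.\ sequence. Hoeffding's inequality, with a union bound over boxes and lengths, gives
\begin{equation}\label{e:good}
\PP\Big(\bigcup_{i<L}\mc G_i^c\Big)\le2|\Lambda|e^{-2\lambda^2}.
\end{equation}

\subsection{One more replica}

\begin{lemma}[{\bf The next replica is almost fresh}]\label{l:replica}
There is a $C_1=C_1(d,\rho)$ such that, for $0\le i<L$,
\[
\EE[Y_{i+1}\mid\mc H_i]\ge\EE_\nu[Y]-C_1r^{-\delta}\qquad\text{on }\mc G_i.
\]
\end{lemma}

\begin{proof}
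Condition on $\mc H_i$ and assume that $\mc G_i$ holds.

\medskip\noindent{\bf 1. Truncation.}
Stop the observer, with output $0$, if its next query would make $\sum_\Delta k_\Delta m_\Delta$ exceed $T$. Suppose first that the answers are i.i.d.\ Bernoulli$(\rho)$. By~\eqref{e:reveal}, the truncation lowers the mean output by at most
\begin{equation}\label{e:trunc}
T^{-1}\sum_\Delta k_\Delta\,\EE_\nu[Ym_\Delta]\le T^{-1}Lr^{1.01}r^{0.61}\le2r^{-\delta}.
\end{equation}
Truncation can only lower the output. It therefore remains to compare the truncated replica with the truncated observer that receives i.i.d.\ answers. From now on $m_\Delta$ refers to the truncated replica.

\medskip\noindent{\bf 2. Relative entropy.}
For $x\in\Delta$ put $z(x)=(\eta(x)-\rho)\one_{\{x\in\mc K_\Delta\}}$. For $0\le m<V$, let $Z_{\Delta,m}$ be the average of $z$ over the last $V-m$ sites in the ordering of $\Delta$ used by replica $i+1$. Given its seed, the sites it has drawn and the answers so far, its $(m+1)$-st answer in $\Delta$ has mean $\rho+Z_{\Delta,m}$.

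The relative entropy of Bernoulli$(q)$ with respect to Bernoulli$(\rho)$ is at most $(q-\rho)^2/(\rho(1-\rho))$. Let $\mathsf H$ be the relative entropy of the joint law of seed and answers, with respect to the law with i.i.d.\ answers. The chain rule, and Jensen's inequality to remove the conditioning on the drawn sites, give
\begin{equation}\label{e:KL}
\mathsf H\le\frac1{\rho(1-\rho)}\sum_\Delta\EE\Big[\sum_{m<m_\Delta}Z_{\Delta,m}^2\Big].
\end{equation}

\medskip\noindent{\bf 3. The first half of a box.}
Put $V'=\lfloor V/2\rfloor$ and
\[
O_\Delta=\big\{|Z_{\Delta,m}|\le4\lambda\sqrt{k_\Delta}/V\text{ for all }m\le V'\big\}.
\]
The quantity $(V-m)Z_{\Delta,m}$ is the sum of $z$ over a final segment of a uniform ordering of $\mc K_\Delta$. For a segment of fixed length, the mean of this sum is at most $\lambda\sqrt{k_\Delta}$ in absolute value, by $\mc G_i$. By Hoeffding's inequality for sampling without replacement~\cite{H63}, the sum deviates from its mean by more than $\lambda\sqrt{k_\Delta}$ with probability at most $2e^{-2\lambda^2}$. Hence $\PP(O_\Delta^c)\le2Ve^{-2\lambda^2}$.

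\medskip\noindent{\bf 4. The second half of a box.}
Condition further on $\eta$, the seed, the orderings of the other boxes and the first $V'$ sites in the ordering of $\Delta$. This determines $O_\Delta$ and $\{m_\Delta>V'\}$. For $m\ge V'$, the variable $Z_{\Delta,m}$ is the mean of a uniform sample of size $V-m$ from a population of size at least $V/2$. The population has at most $k_\Delta$ non-zero entries, all in $[-1,1]$. The conditional second moment of $Z_{\Delta,m}$ is thus at most
\[
Z_{\Delta,V'}^2+\frac{2k_\Delta}{V(V-m)}.
\]
Combining the two halves, we obtain
\[
\EE\Big[\sum_{m<m_\Delta}Z_{\Delta,m}^2\Big]
\le\frac{16\lambda^2k_\Delta}{V^2}\,\EE[m_\Delta]
+\frac{k_\Delta}V\big(16\lambda^2+2+2\log V\big)\,\PP(m_\Delta>V')
+V\,\PP(O_\Delta^c).
\]
We have $\PP(m_\Delta>V')\le2\EE[m_\Delta]/V$, $\log V\le C\lambda^2$ and $\sum_\Delta k_\Delta m_\Delta\le T$. So~\eqref{e:KL} yields
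\[
\mathsf H\le C\lambda^2TV^{-2}+C|\Lambda|^2e^{-2\lambda^2}\le Cr^{-0.11}.
\]
The lemma follows from Pinsker's inequality and~\eqref{e:trunc}.
\end{proof}

\subsection{Proof of Theorem~\ref{t:conc}}

\begin{proof}
Let $\bar Y=L^{-1}\sum_{i=1}^LY_i$. Apply the Azuma--Hoeffding inequality to the differences $Y_i-\EE[Y_i\mid\mc H_{i-1}]$. With Lemma~\ref{l:replica} and~\eqref{e:good}, this gives
\[
\PP\big(\bar Y<\EE_\nu[Y]-(C_1+1)r^{-\delta}\big)\le e^{-Lr^{-2\delta}/2}+2|\Lambda|e^{-2\lambda^2}\le Ce^{-r^{2\delta}/2}.
\]
Given $\eta$, the $Y_i$ are i.i.d.\ with mean $u(\eta)$. By Chebyshev's inequality, $\bar Y\le u(\eta)+r^{-\delta}$ with conditional probability at least $\frac12$. These two bounds imply~\eqref{e:conc}. For large $r$, \eqref{e:concQ} follows by applying~\eqref{e:ent} to the event in~\eqref{e:conc}. For bounded $r$ it holds after increasing $C$.
\end{proof}

\section{Persistence of ballistic stretches}\label{s:pers}

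We prove Theorem~\ref{t:pers} by extending a stretch from one scale to the next. The extension step is stated in Section~\ref{s:junction}, proved in Sections~\ref{s:resample}--\ref{s:observe}, and iterated in Section~\ref{s:iterate}.

\subsection{The extension step}\label{s:junction}

Let $g$ be a ballistic weight of speed $a$, with constants $p$ and $K$. Define bad times with $b=a/4$. Fix $J\in\N$ such that
\begin{equation}\label{e:J}
(1-a)J\ge K,\qquad bJ/2\ge2R,\qquad\eps_J\le ap/16.
\end{equation}
Let $Q$ be $(A,r_0)$-tame, and let $P^*$ be $P_Q$ conditioned on the first $r_0$ steps being forced. Let $\sigma_j$ be the hitting time of level $j$, and define
\begin{align*}
S_j&=\{h(X_s)>as\text{ for }1\le s\le\sigma_j\},\qquad f(j)=P^*(S_j),\\
E_j&=S_j\cap\{h(X_t)\le j-b(\sigma_j-t)\text{ for }0\le t\le\sigma_j\}.
\end{align*}
The events $S_j$ decrease in $j$, and $j\le\sigma_j\le j/a$ on $S_j$.

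\begin{lemma}[{\bf Resampling at a hitting time}]\label{l:junction}
For every integer $M\ge2$ there is a $C$, not depending on $r_0$ or $Q$, such that for all integers $j,r$ with $\max(r_0,r/2)\le j\le r$,
\begin{equation}\label{e:junction}
f(Mr)\ge\kappa^J\Big[p\,P^*(E_j)-P^*(E_j,\ \sigma_j\text{ is $J$-bad})-Cr^{-\delta}\Big].
\end{equation}
\end{lemma}

The point is that $M$ enters only through the error term. In the proof we may take $r$ large. Put
\[
n=\lceil Mr/a\rceil,\quad N=3n,\quad w=r^{3/5},\quad\ell=\lceil r^{9/20}\rceil,\quad t_1=\lfloor r/4\rfloor.
\]
The events in~\eqref{e:junction} are determined by the clocks and the walk up to time $N$. Let $\mc R$ be the event that every token that visits $B_{3N}$ during $[0,N]$ has a trajectory of diameter at most $w$ in that period. Summing~\eqref{e:srw} over the starting sites gives $P^*(\mc R^c)\le C/r$.

On $\mc R$, only labels that start in $B_{3N}$ matter. Let $\varphi$ be the density, with respect to $\nu$, of the marginal of $Q$ on $B_{3N}$. By~\eqref{e:tame}, $\int(\varphi-(3N)^A)^+\,d\nu\le1/(3N)$. At the cost of an error $C/r$, we may thus replace $Q$ by the law whose density is proportional to $\min(\varphi,(3N)^A)$. So we assume that $dQ/d\nu$ depends on finitely many sites and that
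\begin{equation}\label{e:H0}
H(Q\mid\nu)\le C\log r.
\end{equation}

Partition $\Z^d$ into cubes of side $\ell$. The \emph{boxes} are the cubes that meet $B_{2N}\cap\{h\ge j-2w\}$. Their union $\Lambda$ lies in $B_{3N}\cap\{h\ge j-3w\}$. In particular, $|\Lambda|\le r^{d+1}$, and $\Lambda$ is at distance more than $w$ from $B_{t_1+R}$. Since $d\ge2$, each box has $V=\ell^d\ge r^{0.9}$ sites.

\subsection{Resampling}\label{s:resample}

Fix a time $t_0\in[0,t_1]$, to be chosen in Section~\ref{s:shuffle}. Call a token \emph{boxed} if it lies in $\Lambda$ at time $t_0$. On $E_j$ we have $\sigma_j>t_1$, and we build a second environment from the same clocks. The boxed tokens that are not seen during $[t_1,\sigma_j)$ keep their labels. All other tokens receive new independent Bernoulli$(\rho)$ labels.

Start a walk in this environment from $X_{\sigma_j}+Je_1$ at time $\sigma_j+J$, using the variables $U_t$, $t\ge\sigma_j+J$. Let $\widetilde X_s$ be its displacement after $s$ steps. Let $g_n$ be the function of an $n$-step path given by $E[g(X)\mid X_0,\dots,X_n]$. It has mean $p$ and satisfies $(W1)$ and $(W2)$ with $s$ restricted to $[0,n]$. Put $G=g_n(\widetilde X)$ on $E_j$, and $G=0$ otherwise.

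We claim that
\begin{equation}\label{e:step1}
f(Mr)\ge\kappa^J\Big[E^*[G]-P^*(E_j,\ \sigma_j\text{ is $J$-bad})-P^*(\mc R^c)\Big].
\end{equation}
Suppose that $G>0$, that $\mc R$ holds, and that $\sigma_j$ is not $J$-bad. This event does not involve $U_{\sigma_j},\dots,U_{\sigma_j+J-1}$. Since $\sigma_j\ge r_0$, the corresponding steps are all forced with conditional probability $\kappa^J$. Suppose that they are. Because $G\le1$, it suffices to show that $S_{Mr}$ then occurs.

By $(W1)$ and~\eqref{e:J}, after $s\le n$ steps the second walk is at level at least
\begin{equation}\label{e:level}
j+J+as-K\ge j+a(J+s).
\end{equation}
On $\mc R$, every token that it sees is therefore boxed. If such a token had been seen by $X$ at a time $t<\sigma_j$, then in time $k=\sigma_j+J+s-t\ge J$ it would have gained at least
\[
b(\sigma_j-t)+a(J+s)-2R\ge bk/2
\]
levels, and $\sigma_j$ would be $J$-bad. Hence the second walk sees only unchanged labels, and coincides with $X$ for $n$ steps. Now $j>a\sigma_j$, $an\ge Mr$ and~\eqref{e:level} give $S_{Mr}$. This proves~\eqref{e:step1}.

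To obtain Lemma~\ref{l:junction}, it remains to find $t_0$ such that
\begin{equation}\label{e:goal}
E^*[G]\ge p\,P^*(E_j)-Cr^{-\delta}.
\end{equation}

\subsection{Shuffling}\label{s:shuffle}

The event $E_j$ and the variable $G$ depend on the walk up to time $t_1$ only through
\[
\xi=\Big(X_{t_1},\ \one_{\{h(X_s)>as\text{ for }1\le s\le t_1\}},\ \max_{t\le t_1}\big(h(X_t)-bt\big)\Big),
\]
which takes at most $Cr^{d+2}$ values. Call a clock \emph{inner} if its edge is contained in a box, and \emph{outer} otherwise. Let $\xi'$ be defined like $\xi$, with the inner clocks ignored. On $\mc R$, no token seen up to time $t_1$ has visited $\Lambda$, so that $\xi'=\xi$. For the proof of~\eqref{e:goal} we continue the walk from $\xi'$ at time $t_1$, in the true environment, and compute $E_j$, $\sigma_j$ and $G$ accordingly. This changes each side of~\eqref{e:goal} by at most $C/r$.

Let $\mc A$ be generated by the outer clocks in $[0,t_1]$, by $U_0,\dots,U_{t_1-1}$ and by $\xi'$. For $t\le t_1$, let $\varphi_t$ be the density, with respect to $\nu$, of the conditional law of $\eta_t$ given $\mc A$. Almost surely, these densities all depend on a common finite set of sites. The clocks and the $U_t$ are independent of $\eta_0$. Conditioning on a variable with $k$ values raises the mean relative entropy by at most $\log k$. By~\eqref{e:H0},
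\[
E^*\big[H(\varphi_0\nu\mid\nu)\big]\le C\log r.
\]

The inner clocks are independent of $(\mc A,\eta_0)$. Given $\mc A$, the configuration thus evolves as an exclusion process within the boxes, interrupted by deterministic transpositions. The transpositions preserve relative entropy with respect to $\nu$. Between them it decreases at rate at least $4\mc D(\sqrt{\varphi_t})$, because $(x-y)(\log x-\log y)\ge4(\sqrt x-\sqrt y)^2$. Integrating over $[0,t_1]$, we find a deterministic $t_0$ with
\begin{equation}\label{e:t0}
E^*\big[\mc D(\sqrt{\varphi_{t_0}})\big]\le\frac{C\log r}r,\qquad
E^*\big[H(\varphi_{t_0}\nu\mid\nu)\big]\le C\log r.
\end{equation}
For any density $\varphi$, the function $(\Pi\sqrt\varphi)^2$ is fixed by $\Pi$. Hence
\[
\|\varphi-\Pi\varphi\|_{L^1(\nu)}\le2\|\varphi-(\Pi\sqrt\varphi)^2\|_{L^1(\nu)}\le4\|\sqrt\varphi-\Pi\sqrt\varphi\|_{L^2(\nu)}.
\]
Proposition~\ref{p:gap} and~\eqref{e:t0} now give
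\begin{equation}\label{e:shuffle}
E^*\big[\|\varphi_{t_0}-\Pi\varphi_{t_0}\|_{L^1(\nu)}\big]\le C\ell\sqrt{\frac{\log r}r}\le Cr^{-\delta}.
\end{equation}

Let the \emph{seed} consist of the inner clocks in $(t_0,t_1]$, all clocks after $t_1$, the variables $U_t$ with $t\ge t_1$, and the new labels, indexed by the positions of the tokens at time $t_0$. The seed is independent of $(\mc A,\eta_{t_0})$, and together these determine both walks after time $t_1$. By~\eqref{e:shuffle}, shuffling the labels in the boxes at time $t_0$ changes their joint law by at most $Cr^{-\delta}$ in total variation.

\subsection{The walk as an observer}\label{s:observe}

Put $D=|B_R|(4w+R)/b$. Let $E'$ be the event that $E_j$ holds and at most $D$ boxed tokens are seen during $[t_1,\sigma_j)$. On $\mc R$, boxed tokens stay at levels at least $j-4w$ up to time $N$. On $E_j\cap\mc R$ they can thus be seen only in the last $(4w+R)/b$ steps before $\sigma_j$. Consequently,
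\begin{equation}\label{e:Eprime}
E_j\cap\mc R\subset E'\subset E_j.
\end{equation}
Let $\mc R'\supset\mc R$ be the event that during $[t_0,N]$ each boxed token stays within distance $w$ of its position at time $t_0$. Define
\[
Y^{(1)}=G\,\one_{E'\cap\mc R'},\qquad Y^{(2)}=1-\one_{E'}.
\]

Let $\mc A'$ be generated by $\mc A$ and $\eta_{t_0}|_{\Lambda^c}$. Given $\mc A'$, both variables are outputs of observers of $\eta_{t_0}|_\Lambda$, which query a label when it is first needed. The observer for $Y^{(2)}$ follows the walk from time $t_1$ to time $\min(\sigma_j,r/a)$, and stops with output $1$ if it needs more than $D$ queries. The observer for $Y^{(1)}$ decides $E'$ in the same way and, on $E'$, follows $\widetilde X$ for $n$ steps. Each makes at most $|B_R|N\le r^{1.01}$ queries.

Suppose that these observers are run on an input with law $\nu$. On $E'$, the resampled configuration at time $\sigma_j$ then has law $\nu$, independently of the past, so that $\widetilde X$ has the law of $X$ under $P$. Therefore
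\begin{equation}\label{e:fresh}
\EE_\nu\big[Y^{(1)}+pY^{(2)}\big]\ge p-P^*\big((\mc R')^c\mid\mc A'\big).
\end{equation}
On $\mc R'$, the second walk can see a token from a given box $\Delta$ only while $h(\widetilde X_s)$ lies in a deterministic interval of length $\ell+2w+2R$. By $(W2)$,
\[
\EE_\nu\big[Y^{(1)}m_\Delta\big]\le D+Cw\le r^{0.61},\qquad \EE_\nu\big[Y^{(2)}m_\Delta\big]\le D\le r^{0.61}.
\]
So Theorem~\ref{t:conc} applies to both observers.

We use~\eqref{e:concQ} with the conditional law of $\eta_{t_0}|_\Lambda$ given $\mc A'$. By the chain rule and~\eqref{e:t0}, its relative entropy with respect to $\nu$ has mean at most $C\log r$. Averaging over $\mc A'$, inserting~\eqref{e:fresh}, and removing the shuffle by~\eqref{e:shuffle}, we get
\[
E^*\big[Y^{(1)}+pY^{(2)}\big]\ge p-Cr^{-\delta}.
\]
Thus $E^*[G]\ge E^*[Y^{(1)}]\ge pP^*(E')-Cr^{-\delta}$. By~\eqref{e:Eprime} this implies~\eqref{e:goal}, and Lemma~\ref{l:junction} is proved.\qed

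\subsection{Proof of Theorem~\ref{t:pers}}\label{s:iterate}

\begin{proof}
Put $\beta=\delta/2$ and $c_0=\kappa^Jp/8$. Fix a power of two $M$ with $c_0M^\beta\ge1$. Consider the scales $r=2^ir_0$, $i\in\N_0$, and put $\psi(r)=(r/r_0)^\beta f(r)$. Note that $\psi(r_0)=1$. Call a scale $r$ \emph{leading} if $\psi(r)\ge\psi(r')$ for all scales $r'\le r$. We claim that, for $r_0$ large enough,
\begin{equation}\label{e:extend}
f(Mr)\ge c_0f(r)\qquad\text{for every leading scale }r.
\end{equation}

\paragraph{Case $r=r_0$.}
For $j=r_0$ we have $\sigma_j=r_0$ and $P^*(E_j)=1$. Lemmas~\ref{l:bad} and~\ref{l:junction} give $f(Mr_0)\ge\kappa^J(p-\eps_J-Cr_0^{-\delta})\ge c_0$.

\paragraph{Case $r\ge2r_0$.}
Since $r$ is leading, $f(r)\ge r^{-\beta}$ and $f(r/2)\le2f(r)$. On $S_r$, the sequence $h(X_t)-bt$ has reached $r-br/a=3r/4$ by time $\sigma_r$. Its increments are at most $1$, so it attains a new strict maximum at least $3r/4$ times in $[1,\sigma_r]$. Each such time equals $\sigma_j$ for some $j\in[1,r]$ for which $E_j$ holds. Hence
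\[
\sum_{r/2<j\le r}P^*(E_j)\ge\frac r4f(r).
\]
For these $j$ we have $E_j\subset S_{r/2}$, and $\sigma_j\le r/a$ on $E_j$. By~\eqref{e:bad} and~\eqref{e:J},
\[
\sum_{r/2<j\le r}P^*(E_j,\ \sigma_j\text{ is $J$-bad})
\le E^*\big[\one_{S_{r/2}}N_J(\lfloor r/a\rfloor)\big]\le\frac{pr}8f(r)+C\sqrt r.
\]
Averaging~\eqref{e:junction} over the $r/2$ values of $j$, we find that
\[
f(Mr)\ge\kappa^J\Big[\frac p4f(r)-Cr^{-\delta}\Big].
\]
Since $f(r)\ge r^{-\delta/2}$, this gives~\eqref{e:extend} for large $r_0$.

\paragraph{Conclusion.}
By~\eqref{e:extend}, $\psi(Mr)\ge\psi(r)$ for every leading scale $r$. There is thus another leading scale in $(r,Mr]$. Given $n\ge r_0$, we can therefore find a leading scale $r\in[n,Mn]$, so that $f(n)\ge f(r)\ge(Mn)^{-\beta}$. For $n<r_0$ we have $f(n)=1$. Finally, $\sigma_n\ge n$ and $P_Q(S_n)\ge\kappa^{r_0}f(n)$.
\end{proof}

\section{Proof of the SLLN}\label{s:slln}

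\subsection{The environment seen from the walk}

The next lemma allows us to apply Theorem~\ref{t:pers} at late times.

\begin{lemma}[{\bf Polynomial domination}]\label{l:tame}
There are $A,C<\infty$ such that, for all $r\in\N$, all integers $0\le m\le e^{r^2}$ and all events $S$ that depend only on $\eta|_{B_r}$,
\[
P(\theta_{X_m}\eta_m\in S)\le Cr^A\nu(S)+Cr^{-4}.
\]
\end{lemma}

\begin{proof}
We may take $r$ large. Put $q=|B_r|$, $s=q^{10}$ and $T=s^5$. If $m\le T+s$, then a union bound over $X_m$ gives the bound $|B_{2T}|\nu(S)$, which suffices. Let $m>T+s$. Call a configuration $\zeta$ \emph{balanced} if
\[
\Big|\sum_zp_s(z-y)\zeta(z)-\rho\Big|\le\frac1{2q}\qquad\text{for all }y\in B_{2m}.
\]
The configuration $\eta_{m-T-s}$ has law $\nu$. By Hoeffding's inequality and~\eqref{e:srw}, it fails to be balanced with probability at most $Cm^d\exp(-cs^{d/2}q^{-2})\le Cr^{-4}$. Given the history up to time $m-T-s$, there are at most $CT^d$ possible values of $X_m$, all in $B_m$. It is therefore enough to prove that, for the exclusion process started from a balanced $\zeta$ and for $x\in B_m$,
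\begin{equation}\label{e:local}
\PP(\theta_x\eta_{T+s}\in S)\le C\nu(S)+CT^{-2d}.
\end{equation}

\medskip\noindent{\bf 1. The tokens are far apart at time $s$.}
Let $\mc Y$ be the set of positions at time $s$ of the tokens that occupy $x+B_r$ at time $T+s$. It lies in $B_{2m}$, except with probability $Cqe^{-cT}$. We have $\PP(z\in\mc Y)\le CqT^{-d/2}$ and $\sum_z\PP(z\in\mc Y)=q$. Call two sites \emph{close} if their distance is at most $6s$. By Proposition~\ref{p:neg}, applied to the time-reversed clocks, $\mc Y$ contains eight disjoint close pairs with probability at most
\[
\big(Cq^2s^dT^{-d/2}\big)^8\le CT^{-2d}.
\]
Assume that it does not, and fix a maximal family of disjoint close pairs. It covers at most $14$ points, and no two uncovered points are close. Call $y\in\mc Y$ \emph{isolated} if no other point of $\mc Y$ lies within distance $3s$. An uncovered point that is not isolated lies within $3s$ of a covered point, and each covered point accounts for at most one such point. So at most $28$ points are not isolated.

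\medskip\noindent{\bf 2. Isolated tokens have almost independent labels.}
Condition on the clocks after time $s$, with $\mc Y\subset B_{2m}$ as above. For isolated $y$, follow the token at $(y,s)$ back to time $0$. Let $\widehat\eta(y)$ be its label if it stays in $y+B_s$, and $0$ otherwise. The variables $\widehat\eta(y)$ depend on disjoint sets of clocks, and so are independent. They all agree with $\eta_s(y)$, except with probability $Cqe^{-cs}$. Their means lie within $1/q$ of $\rho$, because $\zeta$ is balanced.

Put $\rho_*=\min(\rho,1-\rho)$. The joint law of the $\widehat\eta(y)$ has density at most $(1+1/(q\rho_*))^q\le e^{1/\rho_*}$ with respect to $\nu$. The projection of $S$ onto the coordinates that correspond to isolated points has $\nu$-measure at most $\rho_*^{-28}\nu(S)$. This proves~\eqref{e:local}.
\end{proof}

\subsection{From a subsequence to all times}

\begin{proposition}[{\bf A positive speed is attained almost surely}]\label{p:main}
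Let $d\ge1$ and $a>0$. If $\limsup_nh(X_n)/n>a$ with positive $P$-probability, then $\liminf_nh(X_n)/n\ge a$ $P$-a.s.
\end{proposition}

\begin{proof}
By Theorem~\ref{t:weight}, there is a ballistic weight of speed $a$.

\paragraph{Case $d=1$.}
Attach i.i.d.\ uniform variables $U_{n,x}$ to the points of $\N_0\times\Z$. Start a walk from every even site, and let a walk at $x$ at time $n$ step to the right if and only if $U_{n,x}\le\alpha(\theta_x\eta_n,e_1)$. These walks cannot cross without meeting, and they coalesce when they meet. By $(W1)$, each has lower speed at least $a$ with the same positive probability. The clocks, labels and uniform variables are ergodic under the shift by two sites. So almost surely some walk that starts to the left of $0$ has lower speed at least $a$. The same then holds for the walk that starts at $0$.

\paragraph{Case $d\ge2$.}
Suppose that $\liminf_nh(X_n)/n<a_0$ with positive probability, for some $a_0<a$. Define
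\[
\mc M_m=\{h(X_m)-am\le h(X_t)-at\text{ for all }t\le m\}.
\]
If $h(X_k)\le a_0k$, then $\mc M_m$ holds for at least $(a-a_0)k/2$ times $m\le k$. Hence there is a $c>0$ such that, with positive probability, $\sum_{m<2^i}\one_{\mc M_m}\ge c2^i$ for infinitely many $i$. By the Borel--Cantelli lemma, this inequality has probability at least $i^{-2}$ for infinitely many $i$. For such $i$ and $n=2^i$,
\[
Z=\sum_{m<n}P(\mc M_m)\ge\frac{cn}{i^2}.
\]
Define
\[
Q=\frac1Z\sum_{m<n}P\big(\mc M_m,\ \theta_{X_m}\eta_m\in\cdot\,\big),\qquad 
r_0=\Big\lfloor\frac{\log n}{4\log(1/\kappa)}\Big\rfloor.
\]
For large $n$ and $r\ge r_0$ we have $n\le e^{r^2}$ and $n/Z\le Cr^2$. By Lemma~\ref{l:tame}, $Q$ is $(A+3,r_0)$-tame once $n$ is large. Put
\[
\mc S_m=\mc M_m\cap\{h(X_{m+s})-h(X_m)>as\text{ for }1\le s\le n\}.
\]
The Markov property and Theorem~\ref{t:pers} give
\begin{equation}\label{e:count}
\sum_{m<n}P(\mc S_m)=Z\,P_Q\big(h(X_s)>as\text{ for }1\le s\le n\big)\ge c\,i^{-2}\,n^{3/4-\delta/2}.
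\end{equation}
However, $\mc S_m$ excludes $\mc M_{m'}$ for $m<m'<n$. The events $\mc S_m$, $m<n$, are thus disjoint, and the left-hand side of~\eqref{e:count} is at most $1$. For large $i$ this is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{t:slln}}

\begin{proof}
Let $v^+$ be the essential supremum of $\limsup_nh(X_n)/n$, and let $v^-\le v^+$ be the essential infimum of $\liminf_nh(X_n)/n$. If $v^+>0$, then Proposition~\ref{p:main} applies to every $a\in(0,v^+)$ and gives $v^-=v^+$. The exclusion process and assumption~\eqref{e:ass} are invariant under lattice symmetries. So if $v^-<0$, then the same argument for the reflected model gives $v^-=v^+$. In the remaining case $v^-=v^+=0$. Thus $X_n\cdot e_1/n$ converges almost surely to a constant. The other coordinates are treated in the same way.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{A88} E.D. Andjel, A correlation inequality for the symmetric exclusion process, \emph{Ann. Probab.} 16 (1988).

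\bibitem{ACCH19} L. Avena, Y. Chino, C. da Costa and F. den Hollander, Random walk in cooling random environment: ergodic limits and concentration inequalities, \emph{Electron. J. Probab.} 24 (2019), arXiv:1803.03295.

\bibitem{AHR10} L. Avena, F. den Hollander and F. Redig, Large deviation principle for one-dimensional random walk in dynamic random environment: attractive spin-flips and simple symmetric exclusion, \emph{Markov Process. Related Fields} 16 (2010).

\bibitem{AHR11} L. Avena, F. den Hollander and F. Redig, Law of large numbers for a class of random walks in dynamic random environments, \emph{Electron. J. Probab.} 16 (2011).

\bibitem{ASV13} L. Avena, R. dos Santos and F. V\"ollering, Transient random walk in symmetric exclusion: limit theorems and an Einstein relation, \emph{ALEA} 10 (2013).

\bibitem{AT12} L. Avena and P. Thomann, Continuity and anomalous fluctuations in random walks in dynamic random environments: numerics, phase diagrams and conjectures, \emph{J. Stat. Phys.} 147 (2012).

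\bibitem{BSW05} I. Benjamini, O. Schramm and D.B. Wilson, Balanced Boolean functions that can be evaluated so that every input bit is unlikely to be read, \emph{Proc. 37th ACM STOC} (2005).

\bibitem{BHSST19} O. Blondel, M.R. Hil\'ario, R. dos Santos, V. Sidoravicius and A. Teixeira, Random walk on random walks: higher dimensions, \emph{Electron. J. Probab.} 24 (2019).

\bibitem{BHT20} O. Blondel, M.R. Hil\'ario and A. Teixeira, Random walks on dynamical random environments with nonuniform mixing, \emph{Ann. Probab.} 48 (2020).

\bibitem{CLR10} P. Caputo, T.M. Liggett and T. Richthammer, Proof of Aldous' spectral gap conjecture, \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{CZ04} F. Comets and O. Zeitouni, A law of large numbers for random walks in random mixing environments, \emph{Ann. Probab.} 32 (2004).

\bibitem{CKR24} G. Conchon-Kerjan, D. Kious and P.-F. Rodriguez, Sharp threshold for the ballisticity of the random walk on the exclusion process, arXiv preprint (2024).

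\bibitem{CP26} G. Conchon-Kerjan and T. Palaniappan, Law of large numbers for a random walk on dynamic environments with drift, arXiv:2605.26869.

\bibitem{GPV88} M.Z. Guo, G.C. Papanicolaou and S.R.S. Varadhan, Nonlinear diffusion limit for a system with nearest neighbor interactions, \emph{Comm. Math. Phys.} 118 (1988).

\bibitem{HKT20} M.R. Hil\'ario, D. Kious and A. Teixeira, Random walk on the simple symmetric exclusion process, \emph{Comm. Math. Phys.} 379 (2020).

\bibitem{H63} W. Hoeffding, Probability inequalities for sums of bounded random variables, \emph{J. Amer. Statist. Assoc.} 58 (1963).

\bibitem{HS15} F. Huveneers and F. Simenhaus, Random walk driven by the simple exclusion process, \emph{Electron. J. Probab.} 20 (2015).

\bibitem{JOP12} A. Johansson, A. \"Oberg and M. Pollicott, Unique Bernoulli $g$-measures, \emph{J. Eur. Math. Soc.} 14 (2012).

\bibitem{L85} T.M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985, Chapter VIII.

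\bibitem{O26} OpenAI, A directional zero--one law for finite-range-dependent random environments, preprint (2026), github.com/openai/math.

\bibitem{Z02} M.P.W. Zerner, A non-ballistic law of large numbers for random walks in i.i.d.\ random environment, \emph{Electron. Commun. Probab.} 7 (2002).

\end{thebibliography}

\end{document}
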